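\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\defn}[1]{{\bfseries #1}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\es}{\varnothing}
\newcommand{\sm}{\setminus}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\UST}{\mathsf{UST}}
\newcommand{\CRT}{\mathsf{CRT}}
\newcommand{\LE}{\mathsf{LE}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\DeclareMathOperator{\diam}{diam}

\title{The diameter of uniform spanning trees and the Laplacian spectrum}
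\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the diameter of the uniform spanning tree of an arbitrary finite network, from above and below, in terms of the spectrum of the random walk. On $n$-vertex graphs with comparable degrees whose bubble sum is bounded on average, the diameter is of order $\sqrt n$ with Gaussian tails, whatever the mixing time. The same bound gives the sharp estimate $O(n/\sqrt d)$ on all $d$-regular graphs. We also deduce Gromov--Hausdorff--Prokhorov convergence to the continuum random tree for the four-dimensional torus, and for high-dimensional graphs that need not be transitive.
\end{abstract}

\section{Introduction}
The \defn{uniform spanning tree} $\UST(G)$ of a finite connected graph $G$ is a spanning tree of $G$ chosen uniformly at random. This paper concerns its \defn{diameter}, the number of edges in its longest path. We show that on every graph the diameter is controlled by a single function of the spectrum of the random walk.

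On the complete graph with $n$ vertices the diameter is of order $\sqrt n$~\cite{Sze83}, and the rescaled tree converges to Aldous' continuum random tree ($\CRT$)~\cite{Ald93}. The same is expected of all graphs of dimension greater than four. For regular expanders the order $\sqrt n$ was found up to a logarithmic factor in~\cite{Ald90,CHL12}, and for transitive high-dimensional graphs Peres and Revelle~\cite{PR04} identified the limiting distances between finitely many random vertices. Michaeli, Nachmias and Shalev~\cite{MNS21} proved that $\diam(\UST(G))/\sqrt n$ and its reciprocal are tight under three assumptions. Here $p^s$ is the $s$-step kernel of the lazy random walk and $\tmix$ is its uniform mixing time.
\begin{description}
\item[(bal)] The maximum degree is at most $D$ times the minimum degree.
\item[(mix)] $\tmix\le n^{1/2-\alpha}$ for a fixed $\alpha>0$.
\item[(esc)] $\sum_{s\le\tmix}(s+1)\max_v p^s(v,v)\le\theta$.
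\end{description}

This result has since been extended in several directions. Alon, Nachmias and Shalev~\cite{ANS22} proved tightness for graphs of linear minimum degree, which may mix slowly. Makowiec, Salvi and Sun~\cite{MSS23} allowed edge weights and obtained polynomial tails, still assuming (mix). Archer, Nachmias and Shalev~\cite{ANS24} proved Gromov--Hausdorff--Prokhorov (GHP) convergence to the $\CRT$ for transitive graphs satisfying (mix) and (esc), and Archer and Shalev~\cite{AS24} treated dense graphs. Recently Cai~\cite{Cai26} showed that on every transitive graph the expected distance between two random vertices is at least $\sqrt n-1$.

The upper bound of~\cite{MNS21} starts from a part of the tree that is short and easy for the walk to hit, and then applies Hutchcroft's interlacement method~\cite{Hut20}. Finding such a part takes rapid mixing and a uniform bound on the bubble sum. We proceed differently, by resampling one segment of the tree at a time, and need no assumption on the graph.

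\subsection{Statement of the results}
A \defn{network} is a finite connected graph $G=(V,E)$ on $n\ge2$ vertices with positive edge weights. In its $\UST$, the probability of a tree is proportional to the product of its edge weights. Let $P$ be the transition matrix of the lazy random walk, $\pi$ its stationary distribution, and $0=\lambda_1<\lambda_2\le\dots\le\lambda_n\le1$ the eigenvalues of $I-P$. Define
\[
 \cK(t)=\sum_{i=1}^n\frac1{(1+t\lambda_i)^2}.
\]

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that for every network $G$, every $t\ge1$ and every $y\ge\cK(t)$,
\[
 \pr\left(\frac1{C\,\pi_{\max}\,ty}\le\diam(\UST(G))\le C\Bigl(\frac{ty^2}{\pi_{\min}}\Bigr)^{1/3}\right)\ge1-e^{-y}.
\]
\end{theorem}

The two bounds meet in high dimensions.

\begin{corollary}\label{cor:high}
Let $G$ be a connected graph on $n$ vertices that satisfies {\rm(bal)} and
\begin{equation}\label{eq:avg}
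 \frac1n\sum_{v\in V}\sum_{s\le\sqrt n}(s+1)p^s(v,v)\le\theta .
\end{equation}
Then there is $c=c(D,\theta)>0$ such that for all $x\ge1$,
\[
 \pr\bigl(x^{-1}\sqrt n\le\diam(\UST(G))\le x\sqrt n\bigr)\ge1-2e^{-cx^2}.
\]
\end{corollary}

Condition \eqref{eq:avg} follows from (esc), with a different $\theta$, and it also holds when the minimum degree is linear. So Corollary~\ref{cor:high} contains the diameter theorems of both~\cite{MNS21} and~\cite{ANS22}. It drops (mix), replaces the maximum in (esc) by an average, and gives optimal tails.

Write $\trel=1/\lambda_2$.

\begin{corollary}\label{cor:reg}
There is a universal constant $C$ such that every connected simple $d$-regular graph $G$ on $n$ vertices satisfies
\[
 \E\diam(\UST(G))\le C\min\Bigl\{n^{1/3}\Bigl(\sum_{i\ge2}\lambda_i^{-2}\Bigr)^{1/6},\ \sqrt n\,\trel^{1/4},\ \frac n{\sqrt d}\Bigr\}.
\]
\end{corollary}

Each of the three bounds is attained. The last one settles the question of the maximal diameter on regular graphs, raised by Nachmias and Peres~\cite[Section~7]{NP22}. Our proof also controls the distance from the whole tree to the subtree spanned by a few random vertices, and this yields scaling limits.

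\begin{theorem}\label{thm:ghp}
In each of the following cases there are constants $a_G$ such that $\UST(G)$, with distances divided by $a_G$ and with the uniform measure on its vertices, converges in distribution to the $\CRT$ in the GHP topology.
\begin{enumerate}
\item[(a)] $G=\ZZ_m^4$ with $m\to\infty$. Here $a_G$ is of order $m^2(\log m)^{1/6}$.
\item[(b)] $G$ runs through graphs with $n\to\infty$ that satisfy {\rm(bal)} and {\rm(esc)} with fixed parameters and have $\tmix=o(\sqrt n)$. Here $a_G$ is of order $\sqrt n$.
\end{enumerate}
In particular, $\diam(\UST(G))/a_G$ converges in distribution to the diameter of the $\CRT$.
\end{theorem}

Part (a) answers~\cite[Problem~7.3]{ANS24}; the finite-dimensional convergence in this case is due to Schweinsberg~\cite{Sch09}. Part (b) removes transitivity from the main theorem of~\cite{ANS24} and weakens its mixing assumption.

\subsection{Preliminaries}
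We write $X$ for the lazy walk, $\tau_U$ for its hitting time of $U$, and $\tau_U^+$ for its first positive time in $U$. For a finite measure $\mu$ on $V$ we put $\pr_\mu=\sum_v\mu(v)\pr_v$. The uniform mixing time $\tmix$ is the least $s$ with $|p^s(u,v)/\pi(v)-1|\le1/2$ for all $u,v$. Paths are identified with their vertex sets when convenient. The notation $f\preceq g$ means $f\le Cg$ for a universal constant $C$, and $f\asymp g$ means $f\preceq g\preceq f$.

The function $\cK$ is decreasing, and for $t,a\ge1$,
\begin{equation}\label{eq:K}
 \cK(t)\ge1,\qquad \cK(t/a)\le a^2\cK(t),\qquad n\le4t^2\cK(t).
\end{equation}
Since $\sum_{s\le t}(s+1)(1-\lambda)^s\asymp t^2/(1+t\lambda)^2$ for $\lambda\in[0,1]$ and $t\ge1$, we also have
\begin{equation}\label{eq:bubble}
 t^2\cK(t)\asymp\sum_{v\in V}\sum_{s\le t}(s+1)p^s(v,v).
\end{equation}

\subsubsection*{Wilson's algorithm and the sun}
We use three standard facts, all found in~\cite[Chapters~4 and~10]{LP16}. The first is Wilson's algorithm~\cite{Wil96}. Starting from a root, repeatedly run a walk from a new vertex until it hits the current tree and add its chronological loop-erasure, denoted by $\LE$. The outcome is the $\UST$. The second is that, conditioned on containing a given forest, the rest of the $\UST$ is the $\UST$ of the network in which that forest is contracted.

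The third concerns the \defn{sun}, a device used in~\cite{PR04,MNS21}. For $q\in(0,1)$, join each $v\in V$ to one new vertex by an edge whose weight is $2q/(1-q)$ times the total weight at $v$. Let $\cF_q$ consist of the edges of $G$ in the $\UST$ of this network. Wilson's algorithm rooted at the sun generates $\cF_q$ from walks $X[0,\zeta)$ on $G$, whose lifetimes $\zeta\ge1$ are independent and geometric with mean $1/q$. The forest $\cF_q$ can be coupled with $\UST(G)$ so that $\cF_q\subseteq\UST(G)$~\cite[Lemma~10.3]{LP16}.

\subsubsection*{Hitting a walk and its loop-erasure}
The next claim is a form of the exchange argument of Lyons, Peres and Schramm~\cite{LPS03}.

\begin{claim}\label{cl:lps}
Let $\zeta$ be either the hitting time of a nonempty set or an independent geometric time. Let $\xi$ be a fixed finite walk ending at $X_0$, and let $\gamma$ be the loop-erasure of $\xi$ followed by $X[0,\zeta)$. Given $\gamma$, let $\psi(v)$ be the probability that an independent walk from $v$, with a lifetime of the same kind, visits $\gamma$. Then for all $i\ge0$ and $\delta>0$,
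\[
 \pr\bigl(i<\zeta\text{ and }\psi(X_i)<\delta\bigr)\le\delta .
\]
\end{claim}

\begin{proof}
Condition on $X[0,i]$ and on $i<\zeta$, and let $(\eta_1,\dots,\eta_k)$ be the loop-erasure at time $i$, so that $\eta_k=X_i$. Let $J$ be the least $j$ such that $X[i,\zeta)$ visits $\eta_j$, and let $F$ be the conditional distribution function of $J$. The vertices $\eta_1,\dots,\eta_J$ belong to $\gamma$. An independent walk from $X_i$ visits $\{\eta_1,\dots,\eta_j\}$ with probability $F(j)$. Hence $\psi(X_i)\ge F(J)$, and $F(J)<\delta$ has conditional probability at most $\delta$.
\end{proof}

For an integer $t\ge1$ let
\[
 g_t(u,v)=\sum_{s=0}^t\frac{p^s(u,v)}{\pi(v)},\qquad b_t(u)=\sum_v\pi(v)g_t(u,v)^2 .
\]
The kernel $g_t$ is symmetric. The spectral theorem and the Markov property give, respectively,
\begin{equation}\label{eq:energy}
 \sum_u\pi(u)b_t(u)=\sum_i\Bigl(\sum_{s=0}^t(1-\lambda_i)^s\Bigr)^2\le9t^2\cK(t),\qquad
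 \E_x\sum_{0\le i,j<t}g_t(X_i,X_j)\le2\sum_{i<t}P^ib_t(x).
\end{equation}

\begin{claim}\label{cl:cap}
Let $F\subseteq V$, possibly empty. Let $z_1,\dots,z_m$ be vertices, not necessarily distinct, with $\pr_{z_i}(\tau_F>t)\ge1/2$. Then $Z=\{z_1,\dots,z_m\}$ satisfies
\[
 \pr_\pi(\tau_Z\le t,\ \tau_Z<\tau_F)\ge\frac{m^2t}{8\sum_{i,j}g_t(z_i,z_j)} .
\]
\end{claim}

\begin{proof}
Let $Y=\sum_i\sum_{s=0}^t\ind\{X_s=z_i,\ s<\tau_F\}/\pi(z_i)$. Reversing time gives $\E_\pi Y=\sum_i\sum_{s=0}^t\pr_{z_i}(\tau_F>s)\ge m(t+1)/2$. Ignoring $F$ gives $\E_\pi Y^2\le2(t+1)\sum_{i,j}g_t(z_i,z_j)$. Now use $\pr(Y>0)\ge(\E Y)^2/\E Y^2$.
\end{proof}

\subsection{Applications}\label{sec:app}
We derive the two corollaries from Theorem~\ref{thm:main}.

\paragraph{High dimensional graphs.}
By \eqref{eq:bubble}, condition \eqref{eq:avg} gives $\cK(\sqrt n)\le\theta'$ with $\theta'\preceq\theta$. For $1\le a\le\sqrt n$ take $t=\sqrt n/a$ and $y=\theta'a^2$, which \eqref{eq:K} allows. With probability at least $1-e^{-a^2}$ the diameter lies between $\sqrt n/(C'a)$ and $C'a\sqrt n$, where $C'=C'(D,\theta)\ge1$. This proves Corollary~\ref{cor:high} for $C'\le x\le\sqrt n$. Smaller $x$ are covered by decreasing $c$, and for larger $x$ there is nothing to prove.

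Condition (esc) implies \eqref{eq:avg} because $\sum_vp^s(v,v)\le3/2$ for $s\ge\tmix$. In a simple graph of minimum degree $\delta n$, it follows from $p^s(v,v)\le2^{-s}+1/(\delta n)$. It also holds whenever $\sum_{i\ge2}\lambda_i^{-2}=O(n)$. Aldous~\cite{Ald90} conjectured that regular graphs with $\sum_{i\ge2}\lambda_i^{-1}=O(n)$ and polylogarithmic $\trel$ have expected diameter of order $\sqrt n$, and this was disproved in~\cite{MNS21}. The conjecture thus becomes true with $\lambda_i^{-2}$ in place of $\lambda_i^{-1}$, and then needs no assumption on $\trel$.

\paragraph{Regular graphs.}
Integrating over $y$ gives $\E\diam(\UST(G))\preceq(nt\,\cK(t)^2)^{1/3}$ for all $t\ge1$. If $t^2=\sum_{i\ge2}\lambda_i^{-2}$ then $\cK(t)\le2$, which is the first bound of Corollary~\ref{cor:reg}. (On transitive graphs this $t$ is the order of the intersection time of two walks~\cite{PSSS17}.) Connected regular graphs satisfy $\lambda_i\succeq(i-1)^2/n^2$~\cite{LO18}. Hence $\sum_{i\ge2}\lambda_i^{-2}\preceq\sum_{i\ge1}\min\{\trel^2,n^4/i^4\}\preceq n\trel^{3/2}$, which gives the second bound. Finally, $\sum_i(1-2\lambda_i)^2=\operatorname{tr}(2P-I)^2=n/d$, so at most $4n/d$ eigenvalues are below $1/4$. Therefore $\cK(\sqrt d)\le20n/d$, and $t=\sqrt d$ gives the third bound.

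\subsection{Sharpness of Theorem~\ref{thm:main}}
In the $\UST$ of the complete graph, two given vertices are at distance at least $k$ with probability $\prod_{i=2}^k(1-i/n)$. So the upper tail in Corollary~\ref{cor:high} cannot be improved. The limit law in~\cite{Sze83} shows the same for the lower tail.

The upper bound of Theorem~\ref{thm:main} has the right dependence on each of $n$, $t$ and $\cK(t)$. Take a cubic expander on $m$ vertices, replace each edge by a path of length $\ell$, and join $k$ copies in a row by single edges. Then $n\asymp km\ell$, and for suitably chosen joining edges the expected diameter is at least of order $k\ell\sqrt m$. One copy has $\trel\asymp\ell^2$ and $\sum_{i\ge2}\lambda_i^{-2}\asymp m\ell^4$. So $\cK(t)\preceq k$ at $t=\ell^2\sqrt m$, and $(ntk^2)^{1/3}\asymp k\ell\sqrt m$. With $k=1$, and chains of cubic gadgets in place of paths, the first two bounds of Corollary~\ref{cor:reg} are attained. A ring of $n/(d+1)$ cliques, each missing an edge, attains the third.

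Neither $\pi_{\max}$ nor $\pi_{\min}$ can be replaced by $1/n$. The star and the path with edge weights $2^i$ both have bounded $\trel$, and their diameters are $2$ and $n-1$.

We do not claim that the theorem gives the true order on each individual graph. On $\ZZ_m^2$ and $\ZZ_m^3$, for instance, it only reproduces Lawler's bound $(d+2)/3$ on the growth exponent of loop-erased walk~\cite[Chapter~7]{Law91}. We also do not know whether (esc) can be replaced by \eqref{eq:avg} in Theorem~\ref{thm:ghp}(b).

\subsection{Proof outline}
The lower bound, in Section~\ref{sec:lb}, is a short application of Claims~\ref{cl:lps} and~\ref{cl:cap}.

For the upper bound, in Section~\ref{sec:ub}, we sample $M$ vertices and cut the subtree they span into segments. Given the rest of this subtree, a segment is the loop-erasure of an excursion between two sets. We prove that the cube of its length is controlled by the duration of the excursion times the harmonic measure of the segment. This inequality is modelled on Lawler's use of the third moment of escape probabilities~\cite[Chapter~7]{Law91}. The excursion may last long, but this is likely only if the segment is likely to have large harmonic measure, in which case much of the tree hangs on it. Exchangeability of the sample shows that few segments can be so heavy. Resampling converts this into an exponential tail for the number of long segments. We then enlarge the sample, which subdivides the long segments, and repeat at a shorter time scale. Section~\ref{sec:limit} treats scaling limits.

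\section{Lower bound}\label{sec:lb}
\begin{theorem}\label{thm:lb}
Let $t\ge1$ be an integer and $y\ge\cK(t)$. With probability at least $1-e^{-y}$, $\UST(G)$ contains a path $\Gamma$ with $\pi(\Gamma)\succeq1/(ty)$.
\end{theorem}

\begin{proof}
Let $X$ be a stationary walk, $\zeta$ an independent geometric time with mean $100t$, and $\gamma=\LE(X[0,\zeta))$. We first show that
\begin{equation}\label{eq:onebranch}
 \pr\bigl(\pi(\gamma)\ge c/(t\cK(t))\bigr)\ge3/4
\end{equation}
for a universal $c>0$. Call $i\in[0,t)$ good if $i<\zeta$ and $\psi(X_i)\ge1/100$, with $\psi$ as in Claim~\ref{cl:lps}. Each $i$ is good with probability at least $0.98$, so with probability at least $0.96$ there are at least $t/2$ good indices. By \eqref{eq:energy}, with probability at least $0.9$ we have $\sum_{i,j<t}g_t(X_i,X_j)\le180t^3\cK(t)$.

Suppose both events occur. By Claim~\ref{cl:cap}, an independent stationary walk visits $\{X_i:i\text{ good}\}$ by time $t$ with probability $\succeq1/\cK(t)$. It therefore visits $\gamma$ before time $t+\zeta'$ with probability $\succeq1/\cK(t)$, where $\zeta'$ is an independent copy of $\zeta$. By the union bound this probability is at most $101t\,\pi(\gamma)$, which proves \eqref{eq:onebranch}.

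Now generate $\cF_q$ with $q=1/(100t)$ by Wilson's algorithm, starting with $M=\lceil2y\rceil$ independent stationary vertices. Let $a=c'/(ty)$, where $c'=\min\{c,1/1200\}$. If all earlier branches have $\pi$-measure less than $a$, the next walk meets them with probability at most $100t\cdot Ma\le1/4$. By \eqref{eq:onebranch}, its branch then has measure at least $a$ with conditional probability at least $1/2$. So one of the $M$ branches has measure at least $a$, except with probability $2^{-M}\le e^{-y}$. The coupling $\cF_q\subseteq\UST(G)$ finishes the proof.
\end{proof}

\section{Upper bound}\label{sec:ub}
Let $\cT=\UST(G)$. We measure a vertex set $U$ by its \defn{weight}
\[
 \|U\|=\sum_{v\in U}\pi(v)^{1/3},\qquad\text{so that}\qquad \pi_{\min}^{1/3}|U|\le\|U\|\le|U|^{2/3}.
\]

Given a probability measure $\nu$ on $V$, let $x_1,x_2,\dots$ be independent samples from $\nu$, independent of $\cT$. Let $S_M$ be the smallest subtree of $\cT$ containing $x_1,\dots,x_M$. Its \defn{nodes} are these $M$ points together with the vertices of degree at least $3$ in $S_M$. The nodes cut $S_M$ into fewer than $2M$ edge-disjoint paths, called \defn{segments}. The components of $\cT$ with the nodes removed are called \defn{cells}.

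\begin{theorem}\label{thm:ub}
There are universal constants $A,C$ with the following property. For each integer $t\ge1$ there is a probability measure $\nu$ on $V$, given by \eqref{eq:nu} below, such that for all integers $y\ge\cK(t)$ and $0\le j_0\le\lceil\log_2t\rceil$, each of the following holds with probability at least $1-Ce^{-y}$.
\begin{enumerate}
\item[(i)] Every path in $\cT$ has weight at most $Ct^{1/3}y^{2/3}$.
\item[(ii)] For $M=16^{j_0}Ay$, every path inside a cell of $S_M$ has weight at most $C2^{-j_0/4}t^{1/3}y^{2/3}$.
\end{enumerate}
\end{theorem}

\subsection{Bridges}
Let $W_1,W_2$ be disjoint nonempty vertex sets and $W=W_1\cup W_2$. Contract each of $W_1,W_2$ to a vertex, and take the path between these two vertices in the $\UST$ of the resulting network. Its interior $\sigma=(\sigma_1,\sigma_2,\dots)$, which may be empty, is the \defn{bridge} from $W_1$ to $W_2$. For a measure $\mu$ on $V$, the \defn{harmonic measure} of a set $\gamma\subseteq V\sm W$ is
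\[
 H_\mu(\gamma)=\pr_\mu(\tau_\gamma<\tau_W).
\]

By Wilson's algorithm, $\sigma$ is the loop-erasure of the interior of an excursion from $W_1$ conditioned to reach $W_2$. Explicitly, let
\[
 \alpha(v)=\frac{\sum_{w\in W_1}\pi(w)P(w,v)}{\sum_{w\in W_1}\pi(w)\pr_w(X_{\tau_W^+}\in W_2)}\qquad(v\notin W).
\]
The measure $\pr_\alpha$ restricted to $\{X_{\tau_W}\in W_2\}$ has mass at most $1$. The \defn{excursion} is $X[0,\tau_W)$ under this measure, and is empty with the remaining probability. Exchanging $W_1$ and $W_2$ reverses the excursion in time and does not change the law of the set $\sigma$. Put
\[
 V^+=\{v\notin W:\pr_v(X_{\tau_W}\in W_2)\ge1/2\}.
\]
Every vertex outside $W$ belongs to $V^+$ or to its counterpart with $W_1$ and $W_2$ exchanged. By the strong Markov property,
\begin{equation}\label{eq:half}
 \pr_\alpha(\tau_{V^+}<\tau_W)\le2 .
\end{equation}

\begin{lemma}\label{lem:cubic}
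Let $B,U$ be disjoint subsets of $V\sm W$, and let $\cA$ be the event that the excursion avoids $B$. Let $m=\E_\alpha\bigl|\{s<\tau_{W\cup B}:X_s\in U\}\bigr|$. Then, with $0/0=0$,
\[
 \E\left[\frac{\|\sigma\cap U\|^3}{H_{\pi|_U}(\sigma)}\,;\ \cA\right]\le4m .
\]
\end{lemma}

\begin{proof}
For a simple path $\eta=(\eta_1,\dots,\eta_k)$ outside $W\cup B$, let $\tau^+=\tau^+_{\eta\cup W\cup B}$ and define
\begin{align*}
 w(\eta)&=\E_\alpha\bigl|\{s<\tau_{W\cup B}:\LE(X[0,s])=\eta\}\bigr|,& \chi(\eta)&=\ind\{\eta_k\in U\},\\
 a(\eta)&=\E_{\eta_k}\bigl|\{0\le s<\tau^+:X_s\in U\}\bigr|,& e(\eta)&=\pr_{\eta_k}(X_{\tau^+}\in W_2).
\end{align*}
The loop-erasure of a finite walk begins with $\eta$ if and only if there is a time at which the loop-erasure equals $\eta$ and after which the walk avoids $\eta$. This time is unique, being the last visit to $\eta_k$. Writing $Q$ for the restriction of $\pr$ to $\cA$, we obtain
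\begin{equation}\label{eq:last}
 Q(\sigma\text{ begins with }\eta)=w(\eta)e(\eta),\qquad
 \sum_{\eta'\text{ begins with }\eta}w(\eta')\chi(\eta')=w(\eta)a(\eta).
\end{equation}
Also $\sum_\eta w(\eta)\chi(\eta)=m$.

For $k\le|\sigma|$ let $\sigma^k=(\sigma_1,\dots,\sigma_k)$, and write $a_k,e_k,\chi_k$ for the values at $\sigma^k$. Note that $e_k>0$ almost surely on $\cA$, and that $a_k\ge1$ when $\chi_k=1$. Put $\rho_k=a_k/e_k$ and $R_k=\sum_{j\ge k}\chi_j/e_j$. Then \eqref{eq:last} gives
\[
 Q[R_1]\le m,\qquad Q[R_k\mid\sigma^k]\le\rho_k .
\]
Let $z_k=\chi_k/(e_k\sqrt{\rho_k})$. Here and below, terms with $\chi_k=0$ are zero. By Jensen's inequality, $z_j\le Q[\chi_j/(e_j\sqrt{R_j})\mid\sigma^j]$. Therefore
\[
 Q\Bigl[\sum_{j\ge k}z_j\Bigm|\sigma^k\Bigr]
 \le Q\Bigl[\sum_{j\ge k}\frac{R_j-R_{j+1}}{\sqrt{R_j}}\Bigm|\sigma^k\Bigr]
 \le2Q\bigl[\sqrt{R_k}\bigm|\sigma^k\bigr]\le2\sqrt{\rho_k},
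\]
and so
\begin{equation}\label{eq:second}
 Q\Bigl[\Bigl(\sum_kz_k\Bigr)^2\Bigr]\le2Q\Bigl[\sum_kz_k\cdot2\sqrt{\rho_k}\Bigr]=4Q[R_1]\le4m .
\end{equation}
Since $z_k^2a_ke_k=\chi_k$, H\"older's inequality gives
\[
 \|\sigma\cap U\|^3=\Bigl(\sum_kz_k^{2/3}\bigl(\pi(\sigma_k)a_ke_k\bigr)^{1/3}\Bigr)^3\le\Bigl(\sum_kz_k\Bigr)^2\sum_k\pi(\sigma_k)a_ke_k .
\]

It remains to bound the last sum by $H_{\pi|_U}(\sigma)$. By time reversal, $\pi(\sigma_k)a_k$ is the $\pr_{\pi|_U}$-measure of the walks that first enter $\sigma^k\cup W\cup B$ at $\sigma_k$. Multiplying by $e_k$ further requires the walk to reach $W_2$ without another visit to $\sigma^k\cup W_1\cup B$. For such a walk, $k$ is the least index of a vertex of $\sigma$ visited before $\tau_W$. These events are therefore disjoint and contained in $\{\tau_\sigma<\tau_W\}$. The lemma now follows from \eqref{eq:second}.
\end{proof}

\subsection{Remote vertices}
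Fix an integer $t\ge1$ and write $\cK=\cK(t)$. Let $\delta=1/1000$, and fix a universal $\Lambda\ge1$ with $e^{2/\Lambda}\le1+\delta/24$. We sample more often where the bubble $b_t$ is large. Define
\begin{equation}\label{eq:f}
 f=\bigl(I+\Lambda t(I-P)\bigr)^{-1}\Bigl(\cK+\frac{b_t}{9t^2}\Bigr),\qquad
 \nu_t(v)=\frac{f(v)\pi(v)}{\sum_uf(u)\pi(u)} .
\end{equation}
The inverse equals $\sum_{s\ge0}(\Lambda t)^s(1+\Lambda t)^{-s-1}P^s$. It is a stochastic matrix preserving $\pi$, and its first $t$ coefficients are $\succeq1/t$. Together with \eqref{eq:energy} this gives
\begin{equation}\label{eq:fprop}
 f\ge\cK,\qquad \nu_t\ge\frac{f\pi}{2\cK},\qquad Pf\le\Bigl(1+\frac1{\Lambda t}\Bigr)f,\qquad \sum_{s<t}P^sb_t\preceq t^3f .
\end{equation}

For $x\notin W$ let $F_x=W\cup\{v:f(v)<f(x)/2\}$. We call $x$ \defn{remote} if $\pr_x(\tau_{F_x}\le2t)\le\delta$, and we let $B$ be the set of remote vertices. The next two claims say that the walk soon reaches $W$ or $B$, and that from $B$ it creates a path of large harmonic measure.

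\begin{claim}\label{cl:exit}
For every $x\notin W\cup B$ we have $\E_x\tau_{W\cup B}\preceq t\sqrt{f(x)/\cK}$.
\end{claim}

\begin{proof}
Run the walk from $x$ for one round, ending at time $s=\min\{2t,\tau_{F_x}\}$, and let $Y=\ind\{X_s\notin W\}f(X_s)/f(x)$. By \eqref{eq:fprop} and optional stopping, $\E Y\le e^{2/\Lambda}$. Since $x$ is not remote, $\pr(Y\le1/2)\ge\delta$. Hence
\[
 \E\sqrt Y=\tfrac12(1+\E Y)-\tfrac12\E(1-\sqrt Y)^2\le1+\frac\delta{48}-\frac\delta{24}=1-\frac\delta{48}.
\]
Start a new round from the current vertex as long as it lies outside $W\cup B$. Since $f\ge\cK$, more than $k$ rounds are needed with probability at most $(1-\delta/48)^k\sqrt{f(x)/\cK}$. Each round lasts at most $2t$ steps, and the claim follows by summing over $k$.
\end{proof}

\begin{claim}\label{cl:remote}
There is a universal $c_0>0$ such that the following holds. Let $\xi$ be a walk outside $W$ that ends at a remote vertex $x$, and let $\gamma$ be the loop-erasure of $\xi$ followed by $X[0,\tau_W)$. Then
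\[
 \pr_x\bigl(H_{\nu_t}(\gamma)\ge c_0/\cK\bigr)\ge3/4 .
\]
\end{claim}

\begin{proof}
Let $\psi(v)=\pr_v(\tau_\gamma<\tau_W)$, with $\gamma$ held fixed. Call $i\in[0,t)$ good if
\[
 i<\tau_{F_x},\qquad \pr_{X_i}(\tau_{F_x}>t)\ge1/2,\qquad \psi(X_i)\ge\delta .
\]
The first condition fails with probability at most $\delta$. The first holds and the second fails with probability at most $2\delta$, by the Markov property. The first holds and the third fails with probability at most $\delta$, by Claim~\ref{cl:lps}. So with probability at least $1-8\delta$ there are at least $t/2$ good indices. By \eqref{eq:energy} and \eqref{eq:fprop}, with probability at least $0.9$ we have $\sum_{i,j<t}g_t(X_i,X_j)\preceq t^3f(x)$.

Suppose both events occur, and let $Z=\{X_i:i\text{ good}\}$. Claim~\ref{cl:cap} gives $\pr_\pi(\tau_Z<\tau_{F_x})\succeq1/f(x)$. A walk with $\tau_Z<\tau_{F_x}$ starts outside $F_x$, where $\nu_t\ge\pi f(x)/(4\cK)$. Thus $\pr_{\nu_t}(\tau_Z<\tau_W)\succeq1/\cK$. Since $\psi\ge\delta$ on $Z$, the strong Markov property yields $H_{\nu_t}(\gamma)\succeq1/\cK$.
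\end{proof}

\begin{lemma}\label{lem:bridge}
For all disjoint nonempty $W_1,W_2$, all $L>0$ and all $0<h\le c_0/\cK(t)$, the bridge satisfies
\[
 \pr(\|\sigma\|\ge L)\preceq\frac{th}{L^3}+\pr\bigl(H_{\nu_t}(\sigma)\ge h\bigr).
\]
\end{lemma}

\begin{proof}
Let $\mathcal H=\{H_{\nu_t}(\sigma)\ge h\}$, and let $\cA$ be the event that the excursion avoids $B$. Under $\pr_\alpha$, stop the walk when it first visits $B\cap V^+$, if this happens before $\tau_W$. From there it reaches $W_2$ before $W_1$ with probability at least $1/2$. By Claim~\ref{cl:remote}, it does so and produces a bridge in $\mathcal H$ with probability at least $1/4$. So the excursion visits $B\cap V^+$ with probability at most $4\pr(\mathcal H)$. Exchanging $W_1$ and $W_2$, we conclude that $\pr(\cA^c)\le8\pr(\mathcal H)$.

For $i\ge0$ let $U_i=\{v\in V^+\sm B:4^i\cK\le f(v)<4^{i+1}\cK\}$. By \eqref{eq:half} and Claim~\ref{cl:exit}, the quantity $m$ of Lemma~\ref{lem:cubic} for $U=U_i$ is $\preceq2^it$. By \eqref{eq:fprop}, $\pi\le2\cdot4^{-i}\nu_t$ on $U_i$, so $H_{\pi|_{U_i}}(\sigma)\le2\cdot4^{-i}h$ outside $\mathcal H$. Hence
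\[
 \E\bigl[\|\sigma\cap U_i\|^3;\ \cA\sm\mathcal H\bigr]\preceq2^{-i}th .
\]
On $\cA$ the sets $U_i$ cover $\sigma\cap V^+$, so Minkowski's inequality gives $\E[\|\sigma\cap V^+\|^3;\cA\sm\mathcal H]\preceq th$. By Markov's inequality,
\[
 \pr(\|\sigma\cap V^+\|\ge L/2)\preceq th/L^3+\pr(\mathcal H).
\]
The same bound holds with $W_1$ and $W_2$ exchanged, and we add the two.
\end{proof}

\subsection{Counting long segments}
We return to the subtree $S_M$, regarded as marked by its sample points. A cell is adjacent to at most two nodes, since otherwise it would contain a vertex of degree at least $3$ in $S_M$. In particular, the interiors of distinct segments lie in distinct cells. Let $m_k$ be the largest $\nu$-measure of a union of at most $k$ cells. We bound it by the symmetrization argument of Vapnik and Chervonenkis~\cite{VC71}.

\begin{claim}\label{cl:cells}
There is a universal $C_1>1$ such that for $1\le k\le M$ and $r\ge k\log(eM/k)$, each of $m_k$ and $\E[m_k\mid S_M]$ is at least $C_1r/M$ with probability at most $e^{-r}$.
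\end{claim}

\begin{proof}
We may assume that $r$ is an integer, at the cost of doubling $C_1$, and that $r\le M$. Call $I\subseteq\{1,\dots,M+r\}$ separable if $I=\{i:x_i\in U\}$ for a vertex set $U$ with at most $2k$ boundary edges in $\cT$. Such an $I$ is determined by whether $x_1\in U$ and by the set of segments of $S_{M+r}$ with exactly one endpoint in $U$. There are at most $2k$ such segments, among fewer than $4M$. So there are at most $2(2eM/k)^{2k}\le(8e^2)^r$ separable sets.

If $x_{M+1},\dots,x_{M+r}$ all lie in a union of at most $k$ cells of $S_M$, then $\{M+1,\dots,M+r\}$ is separable. By exchangeability, all sets of size $r$ are equally likely to be separable. Hence
\[
 \E m_k^r\le(8e^2)^r\Big/\binom{M+r}{r}\le(8e^2r/M)^r .
\]
By Jensen's inequality, the $r$th moment of $\E[m_k\mid S_M]$ obeys the same bound. Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:long}
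Let $t\ge1$ and $M>y\ge1$ be integers, and suppose that $\nu\ge\beta\nu_t$ for some $0<\beta\le1$. Put
\[
 h=\frac{C_1\log(eM/y)}{\beta M},\qquad L=\Bigl(\frac{thM}y\Bigr)^{1/3},
\]
and assume $h\le c_0/\cK(t)$. Let $N$ be the number of segments of $S_M$ whose interior has weight at least $L$. Then $\pr(N\ge Cz)\le Ce^{-z}$ for every integer $z\ge y$, where $C$ is universal.
\end{lemma}

\begin{proof}
Call the segments counted by $N$ long. Call a segment with interior $\sigma$ heavy if $\pr_{\nu_t}(X_{\tau_{S_M}}\in\sigma)\ge h$, and let $N'$ be the number of heavy segments. Note that $N'\le1/h\le M$. By Wilson's algorithm, given $S_M$, the cell containing the interior of a heavy segment has expected $\nu$-measure at least $\beta h$. So $N'\ge k$ implies $\E[m_k\mid S_M]\ge k\beta h$. For $k\ge y$, Claim~\ref{cl:cells} with $r=k\log(eM/y)$ gives $\pr(N'\ge k)\le e^{-k}$. In particular,
\begin{equation}\label{eq:heavy}
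 \E[N';N'>z]\preceq ze^{-z}.
\end{equation}

Let $I$ range over the proper subsets of $\{1,\dots,M\}$ that contain $1$. Let $S_I$ and $S_{I^c}$ be the subtrees of $\cT$ spanned by the corresponding sample points, and let $\mathcal E_I$ be the event that they are vertex-disjoint. On $\mathcal E_I$ the path joining them is a segment of $S_M$, which we call $\sigma_I$. Every segment arises in this way from exactly one $I$. Let $N_I$ be the total number of long segments in $S_I$ and $S_{I^c}$, each tree having its own nodes. Inserting $\sigma_I$ adds one segment and splits at most two others, so $|N-N_I|\le3$ on $\mathcal E_I$.

Condition on the sample points and on disjoint values of $S_I$ and $S_{I^c}$. The only information this gives about $\cT$ is that it contains these two trees. So the interior of $\sigma_I$ is distributed as the bridge between their vertex sets, while $N_I$ is determined. Apply Lemma~\ref{lem:bridge}, in which $th/L^3=y/M$. With a universal $C_2$, for every integer $k\ge1$,
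\begin{align*}
 k\,\pr(N\ge k)&\le\sum_I\pr(\mathcal E_I,\ \sigma_I\text{ is long},\ N_I\ge k-3)\\
 &\le C_2\sum_I\E\Bigl[\frac yM+\ind\{\sigma_I\text{ is heavy}\}\,;\ \mathcal E_I,\ N_I\ge k-3\Bigr]\\
 &\le C_2\,\E[2y+N';\ N\ge k-6]\\
 &\le3C_2z\,\pr(N\ge k-6)+3C_2\,\E[N';N'>z].
\end{align*}
For $k\ge6C_2z$, this and \eqref{eq:heavy} give $\pr(N\ge k)\le\frac12\pr(N\ge k-6)+C'e^{-z}$ with $C'$ universal. Iterating $2z$ times proves the lemma.
\end{proof}

\subsection{Finishing up the proof}
\begin{proof}[Proof of Theorem~\ref{thm:ub}]
Let $t_j=\lceil2^{-j}t\rceil$ and $J=\lceil\log_2t\rceil$. For $j\le J$ we have $t_j\le2^{1-j}t$, and $\cK(t_j)\le4^jy$ by \eqref{eq:K}. We sample from
\begin{equation}\label{eq:nu}
 \nu=\frac12\,\mathrm{Unif}(V)+\sum_{j\ge0}\frac{\nu_{t_j}}{2(j+1)(j+2)} .
\end{equation}
Let $M_j=16^jAy$, where $A$ is a large universal integer. For $j\le J$ we use Lemma~\ref{lem:long} with $t_j$, $M_j$, $y$ and $\beta=1/(4(j+1)^2)$. The corresponding $h$ satisfies $h\preceq(j+1)^3\log(eA)/(16^jAy)$, so $h\le c_0/(4^jy)$ for all $j$ once $A$ is large. With $A$ fixed, the corresponding $L$ is
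\[
 L_j\preceq(j+1)(2^{-j}t/y)^{1/3}.
\]

For (i), let $j_0=0$ and let $\Gamma$ be a path of maximal weight in $\cT$. For (ii), let $\Gamma$ be a path of maximal weight among those inside a cell of $S_{M_{j_0}}$. Ties are broken by a fixed rule, so $\Gamma$ is determined by $\cT$ and the first $M_{j_0}$ sample points. For $j_0\le j\le J$, the \defn{$j$-pieces} are the components of $\Gamma$ with the nodes of $S_{M_j}$ removed. A $j$-piece is long if its weight is at least $L_j$, and short otherwise.

Put $z_j=(j+1)y$. Each of the following statements fails, while the preceding ones hold, with probability $\preceq e^{-z_j}$.
\begin{enumerate}
\item There are $\preceq z_j$ long $j$-pieces. Indeed, all but at most two of the $j$-pieces are interiors of segments of $S_{M_j}$, so Lemma~\ref{lem:long} applies.
\item The cells containing the long $j$-pieces have total $\nu$-measure $\preceq(j+1)z_j/M_j$. This is Claim~\ref{cl:cells}, with $k\asymp z_j$ and $r\asymp(j+1)z_j$.
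\item These cells contain $\preceq(j+1)z_j$ of the points $x_i$ with $M_j<i\le M_{j+1}$. Indeed, given $\cT$ and the first $M_j$ points, this number is binomial with mean $\preceq(j+1)z_j$, and Chernoff's bound applies.
\end{enumerate}
Since $\sum_je^{-z_j}\preceq e^{-y}$, we may assume that all three hold for all $j_0\le j\le J$.

Each new sample point creates at most two new nodes, and they lie in the same cell of $S_{M_j}$ as the point. So for $j<J$, the long $j$-pieces contain $\preceq(j+1)^2y$ nodes of $S_{M_{j+1}}$, and they split into $\preceq(j+1)^2y$ pieces at level $j+1$. At the starting level $j_0$, the path $\Gamma$ has $\preceq y$ nodes and pieces in case (i), and is a single piece in case (ii). At the last level we use $\nu(v)\ge1/(2n)$, together with $n\le4^{J+1}y$ from \eqref{eq:K}. The long $J$-pieces then contain $\preceq n(J+1)^216^{-J}\preceq y$ vertices.

Follow each vertex of $\Gamma$ through the levels until it becomes a node, falls in a short piece, or ends in a long $J$-piece. The short pieces reached in this way have total weight
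\[
 \preceq\sum_{j=j_0}^J(j+1)^2yL_j\preceq2^{-j_0/4}t^{1/3}y^{2/3}.
\]
There are $\preceq(J+1)^3y$ other vertices. As $\|U\|\le|U|^{2/3}$ and $t\ge2^{J-1}$, their weight is $\preceq(J+1)^2y^{2/3}\preceq2^{-J/4}t^{1/3}y^{2/3}$. This proves both parts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorems~\ref{thm:lb} and~\ref{thm:ub}(i) with $\lceil t\rceil$ and $\lceil C'y\rceil$ in place of $t$ and $y$. For a large universal $C'$, the two failure probabilities sum to at most $e^{-y}$. Every path $\Gamma$ in $\cT$ has $\pi(\Gamma)\le2\pi_{\max}\diam(\cT)$, and a longest path has $\|\Gamma\|\ge\pi_{\min}^{1/3}\diam(\cT)$.
\end{proof}

\section{Scaling limits}\label{sec:limit}
In this section $G$ runs through a sequence of graphs, and the implicit constants in $O(\cdot)$ may depend on any parameter that is fixed along the sequence. The $\CRT$ is normalized as the limit of $\UST(K_m)$ with distances divided by $\sqrt m$~\cite{Ald93}. It is compact and its mass measure has full support.

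We say that there is \defn{finite-dimensional convergence} if, for each $k$, the distances in $\cT$ between $k$ independent uniform vertices, divided by $a_G$, converge jointly in distribution to those in the $\CRT$. Let $\mu$ be the uniform measure on $V$. By~\cite[Theorem~6.1]{ALW16}, in the form for random spaces given in~\cite[Section~6]{ANS24}, finite-dimensional convergence implies GHP convergence if for every $\eps>0$ the variables
\begin{equation}\label{eq:mass}
 \max_{v\in V}\ \mu\bigl(\{u:d_\cT(u,v)\le\eps a_G\}\bigr)^{-1}
\end{equation}
are tight.

\begin{claim}\label{cl:ghp}
Suppose that finite-dimensional convergence holds. Suppose also that there are integers $t=t(G)\to\infty$ such that $\cK(t)=O(1)$, $(t/\pi_{\min})^{1/3}=O(a_G)$, and the measure \eqref{eq:nu} satisfies $\nu\le O(1)\mu$. Then GHP convergence holds.
\end{claim}

\begin{proof}
Fix $\eps,\eps'>0$. In Theorem~\ref{thm:ub}(ii), choose $y$ large and then $j_0$ large. This gives a fixed $M$ such that, eventually along the sequence, every vertex is within distance $\eps a_G/2$ of a node of $S_M$ with probability at least $1-\eps'$. Each node is the median in $\cT$ of three sample points, not necessarily distinct.

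Suppose first that these points are uniform. The distance from a further point to their median is a continuous function of the pairwise distances. So finite-dimensional convergence, the law of large numbers and the full support of the $\CRT$ measure show that the reciprocal mass of the ball of radius $\eps a_G/2$ around the median is tight. Since $\nu\le O(1)\mu$, this remains true for samples from $\nu$. There are at most $M^3$ medians and $\eps'$ is arbitrary, so \eqref{eq:mass} is tight.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ghp}(a)]
Schweinsberg~\cite[Theorem~1.1]{Sch09} proved finite-dimensional convergence with $a_G\asymp m^2(\log m)^{1/6}$. The eigenvalues of the torus are $\asymp|k|^2/m^2$ for $k\in\ZZ^4\cap(-m/2,m/2]^4$, so $\sum_{i\ge2}\lambda_i^{-2}\asymp m^4\log m$. For $t=\lceil m^2\sqrt{\log m}\rceil$ we thus have $\cK(t)=O(1)$ and $(tm^4)^{1/3}\asymp a_G$. By transitivity the function $f$ in \eqref{eq:f} is constant at every scale, so $\nu=\mu$. Apply Claim~\ref{cl:ghp}.
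\end{proof}

From now on we assume the hypotheses of Theorem~\ref{thm:ghp}(b). Since $p^s(u,v)\le2D/n$ for $s\ge\tmix$, they give
\begin{equation}\label{eq:unif}
 \max_v\sum_{s\ge0}(s+1)(1-n^{-1/2})^sp^s(v,v)=O(1),\qquad \max_vb_t(v)=O(n)\quad\text{for }t\le2\sqrt n .
\end{equation}
We obtain finite-dimensional convergence by comparing blocks of the walk with vertices of a complete graph, as in~\cite{PR04,Sch09}. A Poisson approximation for the intersections between blocks makes transitivity unnecessary.

Call $i$ a \defn{local cut time} if $X[i-\tmix,i]\cap X[i+1,i+\tmix]=\es$, and call $[i-\tmix,i+\tmix]$ its window. The next claim is proved by the last-intersection argument of~\cite{MNS21}.

\begin{claim}\label{cl:cut}
For the stationary walk, the probability that a given $i\ge\tmix$ is a local cut time is bounded away from zero.
\end{claim}

\begin{proof}
Let $X,X'$ be independent walks from the same vertex, with independent geometric lifetimes $\zeta,\zeta'$ of mean $\sqrt n$. Let $\mathcal G$ be the Green function of such a walk, and let $e(v)=\pr_v(X[0,\zeta)\cap X'[1,\zeta')=\es)$. Take the last $j<\zeta'$ with $X'_j\in X[0,\zeta)$, and any $i<\zeta$ with $X_i=X'_j$. Then $X[i,\zeta)\cap X'[j+1,\zeta')=\es$. From a stationary start, the expected number of pairs $(i,j)$ with these two properties is therefore
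\[
 1\le\sum_{u,v}\pi(u)\mathcal G(u,v)^2e(v)=\sum_v\pi(v)\,\mathcal G^2(v,v)\,e(v)=O\Bigl(\sum_v\pi(v)e(v)\Bigr),
\]
where $\mathcal G^2$ is the matrix square and we used \eqref{eq:unif}. Both lifetimes exceed $\tmix$ with probability $1-o(1)$, and the claim follows by reversibility.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ghp}(b)]
For $t\le2\sqrt n$, \eqref{eq:unif} and \eqref{eq:K} give $b_t/t^2=O(\cK(t))$, and so $\nu_t\le O(1)\mu$. By Claim~\ref{cl:ghp} with $t=\lceil\sqrt n\rceil$, it suffices to prove finite-dimensional convergence with $a_G$ of order $\sqrt n$. Let
\[
 \omega=\bigl\lfloor(\sqrt n/\tmix)^{1/3}\bigr\rfloor\to\infty,\qquad s=\omega\tmix,\qquad r=\omega^2\tmix ,
\]
so that $\sqrt n\sim\omega r$. Fix $k$ and a small $\eps>0$. Generate the branches of $k$ independent uniform vertices in $\cF_q$, for $q=\eps/\sqrt n$, from $k$ independent walks and their lifetimes. Cut each walk into periods of length $r$. The lifetimes divided by $\omega r$ are tight, so we may restrict attention to the first $O(\omega)$ periods of each walk. Below, ``whp'' means with probability $1-o(1)$.

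\emph{Blocks and cores.} A \defn{block} is the walk during one period, with its first $s$ steps omitted. After $s$ steps the walk is within $2^{-\omega}$ of $\pi$ in total variation. So we can couple the blocks, whp, with independent stationary walks. Let $i_1$ and $i_2$ be the first and last local cut times whose windows lie in a block. The \defn{core} of the block is $\LE(X[i_1+1,i_2])$, and is empty if there are fewer than two such times. In $s$ steps we can test $\lfloor\omega/4\rfloor$ windows separated by $\tmix$ steps. By Claim~\ref{cl:cut}, each test succeeds with conditional probability bounded below. So whp, in every block, $i_1$ and $i_2$ are within $s$ of the two ends.

A \defn{coincidence} is a pair of times, on different walks or more than $\tmix$ apart on one walk, at which the positions agree. A given pair is a coincidence with probability $O(1/n)$. By the union bound, whp no coincidence involves a time within $2s$ of either end of a period, two times in one period, or the period in which a walk is killed. Given a block, an independent block intersects it with probability at most $Dr^2/n=O(\omega^{-2})$. So whp no block intersects two others. We assume all these events.

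Say that a block \defn{hits} an earlier one if it intersects its core. Let $p$ be the probability of this for two independent stationary blocks, and let $\ell$ be the expected size of a core. Clearly $\ell\le r$ and $p=O(r^2/n)$, and these orders are attained. Indeed, by Claim~\ref{cl:cut}, with probability bounded below a block has order $r$ local cut times and contains no coincidence. The positions at these times, apart from $i_1$, are then distinct vertices of the core, so $\ell$ is of order $r$. Apply Claim~\ref{cl:cap} to these vertices, with $t$ the length of a block. By \eqref{eq:energy} and \eqref{eq:unif}, the sum in its denominator is $O(rn)$ outside an event of arbitrarily small probability. So $p$ is of order $r^2/n$. Put
\[
 m=\lceil1/p\rceil,\qquad a_G=\ell\sqrt m .
\]
Then $a_G$ is of order $\sqrt n$ and does not depend on $k$ or $\eps$.

\emph{Wilson's algorithm on blocks.} For each walk in turn, read its blocks in order and keep a list. If the current block hits a block in the list, delete all entries after that block. If it hits a block retained from an earlier walk, attach the list there and stop. Otherwise append it. When the walk is killed, attach the list to the sun.

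This procedure tracks the true branches. After a local cut time, the walk can return to a vertex visited up to that time only through a coincidence. By the events assumed above, a coincidence affects Wilson's algorithm only when a block hits a retained core. If the current block hits no retained core, it adds exactly its own core between its times $i_1$ and $i_2$. That core remains intact until a later block hits it or an earlier core in the list. Thus the true branches consist of the cores of the retained blocks, up to $O(s)$ vertices per period and $O(r)$ vertices per hit or killing.

The number of hits is tight, so these errors total $o(\sqrt n)$ in probability. For the same reason, each path in the forest of blocks consists of a tight number of runs of consecutive blocks. The core sizes are independent and at most $r$. By Kolmogorov's inequality, their sum over a run equals $\ell$ times its length up to $O(r\sqrt\omega)=o(\sqrt n)$ in probability, uniformly over runs. So two starting points are connected in $\cF_q$ exactly when their first blocks are connected in the forest of blocks, and their distance is then $\ell$ times the block distance, plus $o(\sqrt n)$.

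\emph{Comparison with the complete graph.} Consider the indicators that one block hits another. Each is independent of the family of those that share no block with it. There are $O(\omega^3)$ pairs of indicators sharing a block. For two distinct ones, both the product of their means and the mean of their product are $O(\omega^{-4})$. The Chen--Stein bound~\cite[Theorem~2]{AGG89} says that the total variation distance to independent Poisson variables with the same means is at most a constant times the sum of these quantities and of the squared means. Here it is $O(1/\omega)$.

Replace the blocks by independent uniform vertices of $K_m$, and hitting by equality. The same estimate applies, with mean $1/m=p+O(p^2)$, so the two families of indicators can be coupled to agree whp. For these vertices the procedure above is, whp, Wilson's algorithm on $K_m$ with a sun. Its killing probability is $q'=1-(1-q)^r$, which is of order $\eps/\sqrt m$.

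Given its first $i$ vertices, the first branch on $K_m$ ends at the $i$th with probability $q'+(1-q')i/m$. Hence it has at least $\sqrt{\eps m}$ vertices, and all other $k-1$ walks reach it before being killed, except with probability $O(\sqrt\eps)+o(1)$, where the constant does not depend on $\eps$. So outside an event of this probability, the $k$ starting points lie in a single component of each forest. The forests are contained in $\UST(G)$ and $\UST(K_m)$, respectively, so the forest distances are then the tree distances. Letting $n\to\infty$ and then $\eps\to0$ transfers finite-dimensional convergence from $K_m$ to $G$.
\end{proof}

\end{document}
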